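# Gas-Liquid Condensation of Attractive Bosons at Arbitrarily Weak Coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a first-order gas-liquid condensation for the three-dimensional Bose gas with a stable pair potential of fixed finite range and arbitrarily small strength. The theorem holds in the thermodynamic limit, at all temperatures below a constant independent of the coupling. The transition occurs at a strictly negative chemical potential, before the ideal-gas condition for Bose-Einstein condensation is reached, and the Yang-Lee zeros accumulate there. We determine this chemical potential and the liquid density to leading order. Within our family of potentials, the threshold for the transition is the sign change of the scattering length. The condensation is driven by the zero-point energy of the Bose field.

---

A cold Bose gas with attraction may undergo either Bose-Einstein condensation (BEC) or gas-liquid condensation (GLC). Koh [1] argued that the GLC comes first, however weak the attraction. He resummed diagrams for a pairing interaction, leaving the repulsion implicit, and found a zero of the grand partition function at some $\mu_c<0$. This does not yet establish a transition. The exact partition function is positive for real $\mu$, and his $\mu_c$ tends to zero as the volume grows. A transition requires complex zeros that approach the real axis in the thermodynamic limit [2].

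Three groups of results bear on the question.

(1) Variational and field-theoretic arguments predict a Bose liquid at negative scattering length [3,4]. In Bose mixtures, liquids are predicted to arise from a balance between the mean-field energy and the Bogoliubov energy [5]. We use such a balance for a single species.

(2) Rigorous equations of state are known for interactions of infinite range, namely in the van der Waals limit [6] and for the pairing model [7].

(3) In the continuum, a GLC at finite range was proved with Kac-type two- and four-body forces, for classical particles [8] and for quantum particles with Boltzmann statistics [9]. Recent classical results treat interactions that are defined through a fixed partition into boxes or are saturated [10], and specially constructed pair potentials with long tails [11]. On the lattice, hard-core bosons are covered by Kennedy's theorem on the anisotropic ferromagnet [12].

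We know of no earlier proof of a GLC for continuum bosons with a translation-invariant pair potential of finite range. We give one here, with no Kac scaling and no many-body force.

Put $\hbar^2/2m=k_B=1$. Let $g,h$ be smooth real radial functions supported in the unit ball of $\mathbb R^3$, with $g\ne0$, $\int g=0$, $h\ge0$ and $\int h=1$. For $b,\lambda>0$ we consider spinless bosons on a torus $\mathbb T$ of side $L$, with

$$H=-\sum_i\Delta_i+\sum_{i<j}v(y_i-y_j),\qquad v=\lambda\,g*g+\lambda^2b\,h*h. \tag{1}$$

The potential is superstable and has range at most 2. For small $\lambda$ it has a repulsive core and an attractive outer part. The Born series gives the scattering length:

$$8\pi a_s=\lambda^2(b-b_*)+O(\lambda^3),\qquad b_*=\frac12\int\frac{\hat g^4}{k^2}\frac{dk}{(2\pi)^3}. \tag{2}$$

The Hartree energy $\frac12\rho^2\int v$ is convex in $\rho$, so it predicts no GLC. The relevant energy density, in the variable $x=\lambda\rho$, is

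$$E(x)=\frac b2x^2+\frac12\int\Big(\sqrt{k^4+2xk^2\hat g^2}-k^2\Big)\frac{dk}{(2\pi)^3}. \tag{3}$$

Differentiation shows that $E'(0)=\|g\|_2^2/2$ and that $E''$ increases strictly from $b-b_*$ to $b$. Suppose $b<b_*$. Since $(xE'-E)'=xE''$, the ratio $E(x)/x$ has a unique minimizer $x_*>0$, and $E''(x_*)>0$. Put

$$\nu_*=E(x_*)/x_*,\qquad \varepsilon_*=E'(0)-\nu_*>0 .$$

Let $Z_L$ be the grand partition function, and let $p(\mu)=\lim_L TL^{-3}\ln Z_L$ be the pressure [13]. A GLC is a jump of the density $\rho=p'(\mu)$.

**Theorem.** (i) *Let $b<b_*$ and $\epsilon>0$. There are $\lambda_0,T_0>0$ such that, for all $0<\lambda<\lambda_0$ and $0<T<T_0$, there is a $\mu_c$ with*

$$|\mu_c/\lambda+\varepsilon_*|\le\epsilon,\qquad \lambda\rho(\mu_c-)\le\epsilon,\qquad |\lambda\rho(\mu_c+)-x_*|\le\epsilon .$$

(ii) *Let $b\ge b_*$. Any density jump with $\mu/\lambda$ in a fixed bounded interval is $o(1/\lambda)$ as $\lambda,T\to0$.*

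The main difficulty is to obtain an exact jump at fixed $\lambda$ when the free energy of the liquid is known only approximately. We first derive (3) in finite boxes. We then show that an equilibrium state can be cut and glued at a cost far below the energy of an interface. Finally, we compare a state of intermediate density with the exact equilibrium states on either side of it.

Let $a(y)$ be the Bose field, $n=\sum_i\delta_{y_i}$ and $\nu=(\mu+v(0)/2)/\lambda$. For $A\subset\mathbb T$, let $N(A)$ be the particle number, and put

$$\mathcal K(A)=\int_A\nabla a^\dagger\!\cdot\!\nabla a,\qquad \mathcal V(A)=\frac12\int_A\big[\lambda(g*n)^2+b\lambda^2(h*n)^2\big].$$

Then $H-\mu N=\mathcal K(\mathbb T)+\mathcal V(\mathbb T)-\nu\lambda N$. For a state $\Gamma$ with restriction $\Gamma_A$ to $A$, define

$$\mathcal F_\nu(\Gamma;A)=\langle\mathcal K(A)+\mathcal V(A)-\nu\lambda N(A)\rangle_\Gamma-TS(\Gamma_A).$$

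This is superadditive in $A$, because entropy is subadditive. The Gibbs state $\omega_\nu$ minimizes $\mathcal F_\nu(\cdot\,;\mathbb T)$, with minimum $L^3f(\nu)\le0$. The scaled density $x_L(\nu)=-f'(\nu)=\lambda\langle N\rangle/L^3$ is continuous and increasing.

We choose, in this order, a small $\theta$ with $1/\theta\in\mathbb N$, a small $\delta$, a large $\ell$ and a small $\lambda$. We assume $T\le\delta^2$. Let $R=\theta^{-4}$, and let $\xi$ be the least multiple of $\ell/\theta$ with $\lambda\xi^2\ge1$. We use four nested cubic partitions:

- *boxes*, of side $\ell$;
- *tiles*, of side $\theta\xi$;
- *cells*, of side $\xi$;
- *cubes*, of side $R\xi$.

The side $L$ is a large multiple of $R\xi$. Constants $c,C$ do not depend on $\theta,\delta,\ell,\lambda,T,L$.

We need four standard facts.

(1) Let $A$ be a union of tiles. Comparison with the free Neumann gas in each tile gives
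$$S(\Gamma_A)\le\langle\mathcal K(A)+\lambda N(A)\rangle+C|A|. \tag{4}$$

(2) Let $U$ be a ball, or the union of two adjacent boxes, of diameter $d$. If $\int_Uk=0$, then
$$\Big(\int_Uk\,dn\Big)^2\le C\|k\|_\infty^2\,N(U)\big(1+d^2\mathcal K(U)\big). \tag{5}$$
Indeed, $k$ has no diagonal matrix element in the constant mode, and the number of particles outside that mode is at most $Cd^2\mathcal K(U)$.

(3) A measurement with Kraus operators $M_j$ lowers the mean entropy by at most the Shannon entropy of its outcome. This holds because the operators $\Gamma^{1/2}M_j^*M_j\Gamma^{1/2}$ sum to $\Gamma$ and have the same nonzero spectra as $M_j\Gamma M_j^*$.

(4) For $0\le\chi\le1$, the isometry $u\mapsto\chi u\oplus(1-\chi^2)^{1/2}u$ splits a Fock state into a kept part and a lost part [14]. Their entropies sum to at least the original entropy. Normal-ordered expectations in the kept part are obtained by replacing $a$ with $\chi a$.

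We begin with one box $B$. Let $x_B=\lambda N(B)/|B|$, and let $B^-$ be the set of its points at distance more than 1 from its boundary. To control rare high densities, put
$$t(y)=\lambda^2(h*n)^2\,\mathbf 1\{\lambda h*n>\lambda^{-1/2}\}.$$

**Lemma 1.** *Fix $M\ge1$. For $\ell$ large and then $\lambda$ small,*
$$\mathcal K(B)+\mathcal V(B^-)-\frac b4\int_{B^-}t\ \ge\ \begin{cases}|B|\,(E(x_B)-\delta^2),&x_B\le M,\\ cM|B|\,x_B,&x_B>M.\end{cases}$$

*Proof.* Fix $N=N(B)$, and let $N'$ count the particles in the concentric box of half the side. Poincaré's inequality gives $N\le C(N'+\ell^2\mathcal K(B))$. Also $\int_{B^-}(h*n)^2\ge N'^2/|B|$. The left side is therefore at least $c|B|x_B\min\{x_B,(\lambda\ell^2)^{-1}\}$, which proves the second case.

In the first case $t=0$ on $B^-$. We use the excitation representation of [15]. Suppose the bound fails along a sequence $\lambda\to0$ with $x_B\to x$. Then $x>0$, since the left side is nonnegative.

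Remove the particles in the constant mode. The kinetic energy becomes $d\Gamma(D)$, where $D$ is minus the Neumann Laplacian on functions of mean zero. It has compact resolvent, so a subsequence of the states converges in norm.

For $y\in B^-$ put $g_y=g(y-\cdot)$, and let $Q$ project off the constants. Since $\int g_y=0$, the operator $\sqrt\lambda\,g*n(y)$ becomes
$$\sqrt{\lambda/|B|}\,\big[a^\dagger(g_y)\sqrt{N-N_+}+\text{h.c.}\big]+\sqrt\lambda\,d\Gamma(Qg_yQ),$$
where $N_+$ counts excitations. On vectors with bounded $N_+$ it converges to $\sqrt x\,(a(g_y)+a^\dagger(g_y))$. Likewise $\lambda h*n(y)\to x$. By lower semicontinuity and Fatou's lemma, the limiting energy is at least $\frac b2x^2|B^-|+e(G_0)$. Here $G_0=\int_{B^-}|g_y\rangle\langle g_y|\,dy$, and
$$e(G)=\tfrac12\operatorname{tr}\big[(D^2+2xD^{1/2}GD^{1/2})^{1/2}-D\big]$$
is the ground-state energy of the resulting system of oscillators.

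By the method of images, $G_0=\hat g(\sqrt D)\,\mathbf 1_{B^-}\,\hat g(\sqrt D)$. Thus $G_1=\hat g(\sqrt D)^2$ satisfies $G_1\ge G_0$ and $\operatorname{tr}(G_1-G_0)\le C\ell^2$. Differentiate $e$ along the segment from $G_0$ to $G_1$, and use $(D^2+X)^{-1/2}\le D^{-1}$ for $X\ge0$. This gives $e(G_1)-e(G_0)\le Cx\ell^2$.

These computations may be made with finitely many modes, since truncation changes the quadratic form by $o(1)(d\Gamma(D)+1)$. Finally, $e(G_1)/|B|$ is a Riemann sum for the second term of (3), uniformly in $x\le M$. For large $\ell$ this is a contradiction. ∎

**Lemma 2.** *Fix $x\ge0$. For $\ell$ large and then $\lambda$ small, there is a state on $B$ with no particles within distance 3 of the boundary and with the following property. After displacement of the field by the constant $\sqrt{x/\lambda}$,*
$$\langle\mathcal K(B)+\mathcal V(B)\rangle\le|B|(E(x)+\delta^2),\qquad|\langle x_B\rangle-x|\le\delta^2 .$$

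*Proof.* Take the translation-invariant squeezed vacuum with quadrature variances $s(k)$ and $1/s(k)$, where $s>0$ is radial and $s-1\in C_c^\infty(\mathbb R^3\setminus0)$. Its quadratic energy density is
$$\int\Big[\frac{k^2}4(s+s^{-1}-2)+\frac x2\hat g^2s\Big]\frac{dk}{(2\pi)^3}.$$
The infimum over $s$ is the second term of (3). Choose $s$ nearly optimal. Apply fact (4) with a cutoff that rises from 0 to 1 between distances 3 and 4 from the boundary. This costs $O(\ell^2)$.

All moments of the particle number in the localized state are finite and independent of $\lambda$. After the displacement, the $g$-term therefore converges to its quadratic part as $\lambda\to0$. The $h$-term converges to $bx^2|B|/2$, and $\langle x_B\rangle\to x$. ∎

These lemmas and (4) show that, as $\lambda,T\to0$, the pressure converges to $\max_{x\ge0}(\nu x-E(x))$ for each $\nu$. For $b\ge b_*$ the maximizer is unique, so this limit is differentiable. Convexity then proves part (ii).

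From now on $b<b_*$ and $|\nu-\nu_*|\le2\delta$. Put $x_+=x_*$, $x_-=0$, $u_\pm=\sqrt{x_\pm}$ and $u_B=\sqrt{x_B}$. For a union $A$ of boxes, define
$$\mathcal E(A)=\mathcal K(A)+\mathcal V(A)-\nu_*\lambda N(A)+\delta^2|A|,\qquad \mathcal U(A)=\mathcal K(A)+\mathcal V(A)+\lambda N(A),$$
$$\mathcal D_\pm(A)=\sum_{B\subset A}|B|(u_B-u_\pm)^2,\qquad\mathcal D(A)=\sum_{B\subset A}|B|\min_\pm(u_B-u_\pm)^2 .$$
On bounded intervals, $E(x)-\nu_*x\ge c\min_\pm(\sqrt x-u_\pm)^2$. Lemma 1, with a fixed large $M$, gives
$$\mathcal E(A)\ge c\,\mathcal D(A)+c\int_At\ge0,\qquad\mathcal U(A)\le C(\mathcal E(A)+|A|). \tag{6}$$
With (4), it follows for unions of tiles that
$$\mathcal F_\nu(\Gamma;A)\ge\tfrac12\langle\mathcal E(A)\rangle-C\delta|A|. \tag{7}$$
At $\nu=\nu_*$ the last term improves to $C\delta^2|A|$.

Since $f\le0$, translation invariance gives
$$\langle\mathcal E(A)\rangle_{\omega_\nu}\le C\delta|A|,\qquad\langle(x_B-x_*)_+\rangle_{\omega_\nu}\le C\sqrt\delta . \tag{8}$$
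We also have $f(\nu_*)\ge-C\delta^2$ and $f(\nu_*-\delta)\le0$. Lemma 2 gives $f(\nu_*+\delta)\le-\delta x_*+C\delta^2$. By concavity, $x_L(\nu_*-\delta)\le C\delta$ and $x_L(\nu_*+\delta)\ge x_*-C\delta$. Hence there are $\nu_-<\nu_+$ in $[\nu_*-\delta,\nu_*+\delta]$ with
$$x_L(\nu_-)=\theta,\qquad x_L(\nu_+)=x_*-\theta. \tag{9}$$
We shall prove that $\nu_+-\nu_-=O(1/L)$.

To locate the phases we measure the cells. Fix a smooth $j\ge0$, compactly supported inside the unit cube centered at 0, with $\int j^2=1$. For a cell with center $z$, put
$$Y=\lambda\xi^{-3}\sum_ij\big((y_i-z)/\xi\big)^2 .$$
Use the Kraus operators $\cos\alpha(Y)$ and $\sin\alpha(Y)$, where $\alpha$ rises smoothly from 0 to $\pi/2$ on $[x_*/3,2x_*/3]$. We call the outcomes the *labels* $-$ and $+$. After the measurement, the state is supported on $Y\le2x_*/3$ or on $Y\ge x_*/3$, respectively.

The mean kinetic energy increases, inside the cell only, by $\langle\alpha'(Y)^2\sum_i|\nabla_iY|^2\rangle\le C\lambda\xi^{-5}$. Thus one measurement raises the mean free energy by at most 2, and it never lowers the mean of any $\mathcal E(A)$.

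**Lemma 3.** *Let $A$ be one cell, or two cells sharing a face. Suppose a cell of $A$ has label $\sigma$. Then, for $\ell/\xi\le s\le1$,*
$$\langle\mathcal D_\sigma(A)\rangle\le C\big(s^{-1}\langle\mathcal E(A)\rangle+s\xi^3\big). \tag{10}$$
*In particular, two such cells with opposite labels have $\langle\mathcal E(A)\rangle\ge c\xi^3$.*

*Proof.* We use a discrete form of the Modica–Mortola estimate [16]. Let
$$G=\sum|B|(\xi/\ell)^2(u_B-u_{B'})^2,$$
summed over adjacent boxes in $A$. Apply (5) to $\mathbf 1_B-\mathbf 1_{B'}$ and divide by $N(B\cup B')$. This gives $G\le C(\mathcal K(A)+|A|)$.

Let $m_B$ be the function of $u_B$ that equals 0 below $u_+/3$, equals 1 above $2u_+/3$, and is linear in between. If $m_B\ne m_{B'}$, then either one of $u_B,u_{B'}$ lies in $[u_+/6,5u_+/6]$, or $|u_B-u_{B'}|\ge2u_+/3$. Consequently
$$J:=\sum|B|(\xi/\ell)\,|m_B-m_{B'}|\le C(sG+\mathcal D(A)/s).$$

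By the discrete $L^1$ Poincaré inequality, either the boxes with $m_B=0$ or those with $m_B=1$ have total volume at most $CJ$. Hence $\min_\pm\mathcal D_\pm(A)\le C(\mathcal D(A)+J)$.

The label forces $\mathcal D_{-\sigma}(A)\ge c\xi^3$, since otherwise $Y$ would be close to $x_{-\sigma}$. Therefore $\mathcal D_\sigma\le2\mathcal D_{-\sigma}+C\xi^3\le C\mathcal D_{-\sigma}$. Now (6) gives (10).

For opposite labels, add (10) for both signs, use $\mathcal D_++\mathcal D_-\ge c\xi^3$, and take $s$ to be a small constant. ∎

We turn to cutting and gluing. Let $\Lambda$ be a union of cubes, and let $\partial\Lambda$ be the union of those that touch its complement. Put $\Phi_\sigma=u_\sigma/\sqrt\lambda$.

Let $F^\sigma_\nu(\Lambda)$ be the infimum of $\mathcal F_\nu(\Gamma;\Lambda)$ over states that equal the coherent state of amplitude $\Phi_\sigma$ on the 2-neighborhood of $\Lambda^c$. Two such states, for $\Lambda$ and $\Lambda^c$, combine as a tensor product, and their free energies add. Thus
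$$F^\sigma_\nu(\Lambda)+F^\sigma_\nu(\Lambda^c)\ge L^3f(\nu). \tag{11}$$

**Lemma 4.** *Suppose all cells of $\partial\Lambda$ are labeled in $\Gamma$, and $w$ of them have label $-\sigma$. Then*
$$F^\sigma_\nu(\Lambda)\le\mathcal F_\nu(\Gamma;\Lambda)+\frac CR\Big(\theta|\partial\Lambda|+\theta^{-3}\langle\mathcal E(\partial\Lambda)\rangle+\xi^3w\Big).$$

*Proof.* Let $\Lambda_r$ be the set of points at maximum-norm distance more than $r$ from $\Lambda^c$. Take $r\in\theta\xi\mathbb Z$ with $4\xi\le r\le(R-4)\xi$, and put $\Sigma=\Lambda_r\setminus\Lambda_{r+3\theta\xi}$.

Let $\Omega$ be the union of the $w_r$ cells with label $-\sigma$ that meet $\Sigma$. Define the real profile
$$\varphi=\Phi_\sigma+(\Phi_{-\sigma}-\Phi_\sigma)\big(1-\operatorname{dist}_\infty(\cdot,\Omega)/\xi\big)_+ .$$
It satisfies $0\le\varphi\le C\lambda^{-1/2}$ and $|\nabla\varphi|\le C$. A subscript "lab" will mean that the sign is the label of the cell concerned. On $\Sigma$ we have $\varphi=\Phi_{\rm lab}$, except in cells that touch a cell of opposite label.

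Put $g_1(y)=yg(y)$, which has mean zero because $g$ is even. Let
$$\mathcal G=\lambda^2\int_\Sigma|g_1*n|^2,\qquad\mathcal P(\varphi)=\lambda\int_\Sigma(a-\varphi)^\dagger(a-\varphi).$$
On the Fock space of $\Lambda_r$, with Neumann boundary conditions, define
$$\mathcal A(\varphi)=\mathcal K(\Lambda_r)+\mathcal V(\Lambda_r)-\nu\lambda N+C_1\big[\mathcal U(\Sigma)+\theta^{-2}\mathcal G+\theta^{-2}\mathcal P(\varphi)\big].$$
Here $C_1$ is a large constant, and all integrals of squared convolutions are restricted to $\Lambda_{r+1}$. By Lemma 1, $e^{-\mathcal A/T}$ is of trace class.

*(a) Cutting.* We claim that every state $\Gamma'$ on $\Lambda_r$ satisfies
$$F^\sigma_\nu(\Lambda)\le\langle\mathcal A(\varphi)\rangle_{\Gamma'}-TS(\Gamma')+C\big(|\Sigma|+\xi^3w_r+\delta|\partial\Lambda|\big). \tag{12}$$

Choose $\chi=\cos\vartheta$ equal to 0 outside $\Lambda_{r+\theta\xi}$ and to 1 on $\Lambda_{r+2\theta\xi}$. We take $0\le\vartheta\le\pi/2$ and $|\nabla^k\vartheta|\le C(\theta\xi)^{-k}$ for $k=1,2$. Apply fact (4) to the displaced field $a'=a-\varphi$. In normal-ordered expectations this replaces $a$ by $\varphi+\chi a'$.

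The kinetic energies of the kept and lost parts in $\Sigma$ are at most $C\langle\mathcal K(\Sigma)+\theta^{-2}\mathcal P(\varphi)\rangle+C|\Sigma|$. By (4), the lost entropy obeys the same bound.

For the interaction, consider
$$\tilde n=(\varphi+\chi a')^\dagger(\varphi+\chi a')=\chi^2n+(1-\chi^2)\varphi^2+\chi(1-\chi)\varphi\,(a'+a'^\dagger).$$
For real $k$, normal ordering bounds the new expectation of $(k*n)^2$ by $\langle(k*\tilde n)^2+k^2*\tilde n\rangle_{\Gamma'}$. Let $U_y$ be the unit ball around $y$, and put $n_1=N(U_y)$. The $h$-term and the term $\lambda g^2*\tilde n$ are bounded by $C(1+\lambda^2n_1^2)$. Moreover
$$n_1(y)\le\int_{|y'-y|\le2}h*n(y')\,dy', \tag{13}$$
so these contributions are controlled by $\mathcal V(\Sigma)+|\Sigma|$.

It remains to bound the three parts of $g*\tilde n$.

- Taylor's formula gives
$$g*(\chi^2n)=\chi^2\,g*n-\nabla\chi^2\cdot(g_1*n)+O((\theta\xi)^{-2})\,n_1 .$$
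Its square, multiplied by $\lambda$, is at most $C[\lambda(g*n)^2+\theta^{-2}\lambda^2|g_1*n|^2+\lambda^2n_1^2]$.

- The same expansion, with $\int g=\int g_1=0$, gives $g*((1-\chi^2)\varphi^2)=O(\lambda^{-1/2})$.

- The last part is $a'(k_y)+a'^\dagger(k_y)$, where $k_y=g_y\chi(1-\chi)\varphi$. On $U_y$, the function $k_y$ is an $O(\lambda^{-1/2})$ multiple of $g_y$ plus a remainder $O(\lambda^{-1/2}(\theta\xi)^{-1})$. Poincaré's inequality applies to the mean-zero part. The square, multiplied by $\lambda$, is thus at most $C[1+\mathcal K(U_y)+\theta^{-2}\lambda\int_{U_y}a'^\dagger a']$.

After integration, all these terms are covered by the bracket in $\mathcal A$ and by $C|\Sigma|$. Where $\chi$ is constant on $U_y$, the interaction is either unchanged or that of a coherent state.

Finally, fill $\Lambda\setminus\Lambda_r$ with the coherent state $\varphi$. If $\sigma=+$, use the state of Lemma 2 in every box near which $\varphi\equiv\Phi_+$. The free-energy density of the filling is at most $C\delta$ outside a volume $C\xi^3w_r$, and at most $C$ inside that volume. This proves (12).

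*(b) Aligning the phase.* A liquid state need not have a definite phase, so $\mathcal P(\varphi)$ need not be small in $\Gamma$. We measure the local phase and then remove it.

In each tile $P\subset\Sigma$, let $j_P$ be the $L^2$-normalized rescaling of $j$. Write $a(j_P)=X_1+iX_2$. Measure $X_1$, and then $X_2$, with Kraus operators $m(X-k-o)$, $k\in\mathbb Z$. Here $m\in C_c^\infty$ is real, $\sum_km(\cdot-k)^2=1$, and the offsets $o$ are independent and uniform on $[0,1]$. Combine the two readings $k+o$ into a complex number $\zeta_P$.

Averaged over outcomes and offsets, this procedure displaces the field by $\eta j_P$, where $\eta$ is a centered random variable with finite moments. It has three consequences.

- On average, $\langle(a(j_P)-\zeta_P)^\dagger(a(j_P)-\zeta_P)\rangle\le C$.
- Given the offsets, the outcomes have entropy at most $C\ln(2+\langle N(P)\rangle)\le C(\lambda\langle N(P)\rangle+|P|)$.
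- The terms of $\mathcal A$ other than $\mathcal P$ change by at most $C\langle\mathcal U(\Sigma)\rangle+C|\Sigma|$. Indeed, terms linear in $\eta$ average to zero, and each squared convolution changes by at most $C|P|^{-1}\langle n_1+1\rangle$.

Put $z_P=\zeta_P/\int j_P$ and $M_P=\int_P(a-z_P)^\dagger(a-z_P)$. Poincaré's inequality bounds the mean of $M_P$ by $C(\theta\xi)^2\langle\mathcal K(P)\rangle+C(\theta\xi)^2$. For a normalized mode $a_0$ in $P$, we have $a_0+a_0^\dagger\le2\sqrt{N(P)+1}$. Hence
$$M_P\ge\big(\sqrt{N(P)+1}-|z_P||P|^{1/2}\big)^2-1 .$$
The triangle inequality gives $\lambda(\sqrt{N(P)}-\Phi_{\rm lab}|P|^{1/2})^2\le\mathcal D_{\rm lab}(P)$. The commutator of $\sqrt{N(P)}$ with the displacement has norm at most $2|\eta|$.

Together these estimates bound the distance of $|z_P|$ from $\Phi_{\rm lab}$. Let $\varphi^\zeta=\varphi\,\zeta_P/|\zeta_P|$ on $P$. The mean of $\theta^{-2}\mathcal P(\varphi^\zeta)$ after the measurement is then at most $C\mathcal R$, where
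$$\mathcal R=\big\langle\mathcal U(\Sigma)+\theta^{-2}\mathcal G+\theta^{-2}\mathcal D_{\rm lab}(\Sigma)\big\rangle_\Gamma+\theta^{-2}\lambda\int_\Sigma(\varphi-\Phi_{\rm lab})^2+|\Sigma| .$$

Bose statistics now allows us to discard the phases:
$$\operatorname{Tr}e^{-\mathcal A(\varphi^\zeta)/T}\le\operatorname{Tr}e^{-\mathcal A(\varphi)/T}. \tag{14}$$
To see this, note that the number-conserving parts of the two operators agree. They form a Schrödinger operator whose semigroup preserves positivity. The remaining source term is a negative multiple of $\int_\Sigma(\varphi^\zeta a^\dagger+\text{h.c.})$. Expand the trace in powers of this source. Each term is bounded in modulus by the corresponding term with $|\varphi^\zeta|=\varphi$. The series converges, because the source is $O(\sqrt{N+1})$ and the rest is bounded below by $c\lambda N-C|\Lambda_r|$.

By the Gibbs variational principle and (14), the Gibbs state $\Gamma'$ of $\mathcal A(\varphi)$ satisfies
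$$\langle\mathcal A(\varphi)\rangle_{\Gamma'}-TS(\Gamma')\le\mathcal F_\nu(\Gamma;\Lambda_r)+C\mathcal R. \tag{15}$$

*(c) Choosing the cut.* Superadditivity and (7) give $\mathcal F_\nu(\Gamma;\Lambda_r)\le\mathcal F_\nu(\Gamma;\Lambda)+C\delta|\partial\Lambda|$. Average (12) and (15) over $r$. A tile belongs to $\Sigma$ with frequency at most $C\theta/R$, and $w_r$ has mean at most $Cw/R$.

We bound the terms of $\mathcal R$ as follows. Use (6) for $\mathcal U$, and (10) with $s=\theta^2$ for $\mathcal D_{\rm lab}$. The last statement of Lemma 3 controls the cells where $\varphi\ne\Phi_{\rm lab}$. For $\mathcal G$, use (5) when $\lambda n_1\le C\lambda^{-1/2}$, and (13) otherwise. This gives
$$\lambda^2|g_1*n(y)|^2\le C\lambda^{1/2}(1+\mathcal K(U_y))+C\int_{|y'-y|\le2}t(y')\,dy',$$
to which (6) applies. The mean of $\mathcal R$ is therefore at most $CR^{-1}(\theta|\partial\Lambda|+\theta^{-3}\langle\mathcal E(\partial\Lambda)\rangle)$. Taking $\delta\le\theta/R$ completes the proof. ∎

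The next estimate has no error proportional to the volume. It plays the role of the comparison of interior partition functions in Pirogov–Sinai theory [17].

**Lemma 5.** *Under the assumptions of Lemma 4, and with $\nu_\sigma$ from (9),*
$$\mathcal F_{\nu_\sigma}(\Gamma;\Lambda)\ge f(\nu_\sigma)|\Lambda|-\frac CR\Big(\theta|\partial\Lambda|+\theta^{-3}\langle\mathcal E(\partial\Lambda)\rangle+\xi^3w\Big).$$

*Proof.* Let $\omega=\omega_{\nu_\sigma}$ and $A=\Lambda^c$, and order the cubes of the torus. By strong subadditivity [18], $S(\omega_A)$ is at least the sum, over cubes in $A$, of their entropies conditioned on all earlier cubes. Averaging over translates of $A$ gives $S(\omega_A)\ge S(\omega)|A|/L^3$. Hence $\mathcal F_{\nu_\sigma}(\omega;A)\le f(\nu_\sigma)|A|$.

Measure the cells of $\partial A$. By (8), (9) and Markov's inequality, each has label $-\sigma$ with probability at most $C\theta$. Lemma 4 and (8) then give
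$$F^\sigma_{\nu_\sigma}(A)\le f(\nu_\sigma)|A|+C\theta|\partial A|/R .$$
Since $|\partial A|\le26|\partial\Lambda|$, inequality (11) gives a lower bound on $F^\sigma_{\nu_\sigma}(\Lambda)$. Lemma 4, applied to $\Gamma$, finishes the proof. ∎

We now show that the interval in (9) is short. Put
$$\nu_0=\tfrac12(\nu_++\nu_-),\qquad\Delta=\tfrac12(\nu_+-\nu_-)\le\delta,\qquad\tau=\theta^{2/3}R^2\xi^3 .$$
Two cubes are neighbors if they touch, and connectedness of sets of cubes refers to this relation. The *block* $Q^*$ of a cube $Q$ consists of $Q$ and its 26 neighbors.

Measuring every cell would cost a fixed amount per volume, which might exceed $\Delta$. We therefore explore $\omega_{\nu_0}$ from a sparse set of *seeds*. The seeds are the cubes in three coordinate planes, together with the cubes in a random set of vertical columns. Each column is chosen independently with probability $s$.

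Start with $\mathfrak B=\emptyset$. Call a cube *examined* if it is a seed or touches a cube of $\mathfrak B$. Repeat the following steps until nothing changes.

(1) Measure all unmeasured cells in the blocks of examined cubes.

(2) Among the cubes whose blocks were treated in step (1), add to $\mathfrak B$ each $Q$ with $\langle\mathcal E(Q^*)\rangle\ge\tau$ in the current conditional state.

Let $\Gamma$ be the final state, and let $\mathbb E$ average over seeds and outcomes. Call an examined cube outside $\mathfrak B$ *good*. Every good cube has $\langle\mathcal E(Q^*)\rangle_\Gamma<\tau$.

Let $\mathfrak B^*$ be the union of the blocks of $\mathfrak B$. Later measurements do not lower mean energies, and a cube lies in at most 27 blocks. Therefore
$$\mathbb E\langle\mathcal E(\mathfrak B^*)\rangle_\Gamma\ge\tau\,\mathbb E\#\mathfrak B/27. \tag{16}$$

All these measurements are diagonal in the particle positions. We may thus sample the positions and the labels of *all* cells in advance, independently of the seeds. The exploration reveals some of these labels.

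Say that a cube has *type* $\pm$ if fewer than one tenth of the cells in its block have label $\mp$. Otherwise it has type 0. Neighboring blocks share at least 8 cubes, so types $+$ and $-$ never touch.

By Lemma 3, the block of a good cube contains at most $C\tau/\xi^3$ adjacent pairs of cells with opposite labels. The isoperimetric inequality then bounds its minority cells by
$$C(\tau/\xi^3)^{3/2}=C\theta R^3. \tag{17}$$
In particular, good cubes have type $\pm$.

We use the following topological fact [19]. If a finite subset of $\mathbb Z^3$ and its complement are both connected, then the sites outside it that touch it form a connected set.

Let $U$ be a component of the unexamined cubes. The seed planes allow us to regard $U$ as a finite subset of $\mathbb Z^3$. Its complement is connected, because the examined set is connected. The cubes bordering $U$ are good and connected, so they have a common type. We call this the *sign* of the cubes of $U$. The sign of a good cube is its own type.

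Let $\Lambda_\pm$ be the union of the cubes of sign $\pm$ outside $\mathfrak B^*$. The two sets do not touch. Each cube of $\partial\Lambda_\sigma$ lies in the block of a good cube of type $\sigma$ that touches $\mathfrak B$. By (17) and $R=\theta^{-4}$, the error in Lemma 5 for $\Lambda_\sigma$ is at most
$$C\theta R^2\xi^3\,\#\mathfrak B=C\theta^{1/3}\tau\,\#\mathfrak B .$$
For small $\theta$, this is much less than the energy in (16).

Split the torus into $\Lambda_+$, $\Lambda_-$ and $\mathfrak B^*$. Apply Lemma 5 to the first two, and (7) and (16) to the third. Including the cost of the measurements, we obtain
$$L^3f(\nu_0)\ge\mathbb E\sum_{\sigma=\pm}\big[f(\nu_\sigma)|\Lambda_\sigma|+\sigma\Delta\lambda\langle N(\Lambda_\sigma)\rangle\big]+c\tau\,\mathbb E\#\mathfrak B-CR^3\,\mathbb E\#\text{seeds}.$$
By (9) and the monotonicity of $x_L$, both signs satisfy
$$f(\nu_\sigma)+\sigma\Delta x_\sigma\ge f(\nu_0)+\theta\Delta .$$

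Let $q(s)$ be the mean fraction of cubes in $\mathfrak B$, and put
$$\mathcal M(s)=L^{-3}\,\mathbb E\sum_\sigma\sum_{B\subset\Lambda_\sigma}|B|\,\langle|x_B-x_\sigma|\rangle\le C .$$
Use $f(\nu_0)\le0$, and absorb $\theta\Delta|\mathfrak B^*|$ into the term $c\tau\#\mathfrak B$. We arrive at
$$\theta\Delta+c\,\theta^{2/3}R^{-1}q(s)\le\Delta\,\mathcal M(s)+C\xi^{-3}(s+R\xi/L). \tag{18}$$

Suppose that $\Delta\ge R\xi/L$. Then (18) implies
$$q(s)\le C_\theta(\Delta+\xi^{-3}s)\qquad(\Delta\le s\le1), \tag{19}$$
where $C_\theta$ may depend on $\theta$. We show that this makes $\mathcal M(\Delta)$ small.

First compare the density with the labels. Measuring all cells preserves the energy bound in (8), up to a constant. Inequality (10) with $s=\sqrt\delta$ then shows that the mean of $|x_B-x_{\rm lab}|$ is at most $C\delta^{1/4}$. By Lemma 3, the mean fraction of blocks with nonconstant labels is at most $CR^3\delta$. Consequently
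$$\mathcal M(\Delta)\le C\delta^{1/4}+CR^3\delta+C\pi, \tag{20}$$
where $\pi$ is the mean fraction of cubes outside $\mathfrak B$ whose type differs from their sign.

Such a cube lies in an unexamined component $U$. If it has type 0, let $\gamma$ be its connected cluster of type-0 cubes. Otherwise, take its cluster of cubes of equal type and fill the holes. The border of this set is connected and has type 0; let $\gamma$ be the type-0 cluster containing it. In both cases $\gamma\subset U$, so $\gamma$ contains no seed. The cube belongs to the *hull* of $\gamma$, which is $\gamma$ together with the cubes that it separates from infinity.

Let $A_\gamma$ be the number of vertical columns meeting $\gamma$. Each horizontal section of the hull has at most $A_\gamma$ cubes, and its boundary cubes belong to $\gamma$. The planar isoperimetric inequality gives
$$\#\operatorname{hull}(\gamma)\le\sqrt{A_\gamma}\,\#\gamma .$$
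A type-0 cluster that meets a seed lies entirely in $\mathfrak B$. Write $\mathcal N$ for the number of cubes, and sum over type-0 clusters that avoid the seed planes. Then
$$\pi\le\mathcal N^{-1}\mathbb E\sum_\gamma\#\gamma\,\sqrt{A_\gamma}\,(1-\Delta)^{A_\gamma},\qquad q(s)\ge\mathcal N^{-1}\mathbb E\sum_\gamma\#\gamma\,\big(1-(1-s)^{A_\gamma}\big).$$

For $A\ge1$ and $\Delta\le1/4$,
$$\sqrt A\,(1-\Delta)^A\le C\int_\Delta^1s^{-3/2}\big(1-(1-s)^A\big)\,ds .$$
To check this, integrate over $[s_0,2s_0]$ with $s_0=\max\{\Delta,1/(2A)\}$. With (19) we obtain
$$\pi\le C\int_\Delta^1s^{-3/2}q(s)\,ds\le C_\theta\big(\sqrt\delta+\xi^{-3}\big).$$

Thus (20) gives $\mathcal M(\Delta)\le\theta/2$ for small $\delta$ and $\lambda$. Inequality (18) at $s=\Delta$ now reads $\theta\Delta/2\le C\xi^{-3}\Delta$, which is false for small $\lambda$. We conclude that
$$\nu_+-\nu_-<2R\xi/L. \tag{21}$$

Let $L\to\infty$ along a subsequence on which $\nu_\pm\to\nu_c$. Then $|\nu_c-\nu_*|\le\delta$. By convexity and (9), the left derivative of $p$ with respect to $\nu$ at $\nu_c$ is at most $\theta$. The right derivative is at least $x_*-\theta$, and by (8) it is at most $x_*+C\sqrt\delta$. Finally,
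$$\mu_c=\lambda\nu_c-v(0)/2=-\lambda\big(\varepsilon_*+O(\delta)+O(\lambda)\big).$$
Taking $\theta$ and $\delta$ small compared with $\epsilon$, and $T_0=\delta^2$, proves part (i). ∎

We can now return to the question of [1]. *For potentials (1) with $b<b_*$, an arbitrarily weak interaction produces the GLC while the chemical potential is still negative.* The value $\mu_c\simeq-\varepsilon_*\lambda$ is independent of the volume. Since $T_0$ does not depend on $\lambda$, the theorem includes $T\gg|\mu_c|$, where the fugacity at the transition is just below the ideal BEC value 1.

*Every complex neighborhood of $\mu_c$ contains zeros of $Z_L$ for all large $L$.* Otherwise Vitali's theorem would make $p$ analytic at $\mu_c$, as in [2]. These zeros are not real.

The role that [1] assigns to bosons of zero momentum also has a precise counterpart. By (6) and (8), the kinetic energy density near the transition is bounded. In the liquid, the fraction of particles with $|k|>\kappa\sqrt\lambda$ is therefore at most $C/\kappa^2$ for every $\kappa$. These slow particles form the background whose concave zero-point energy, the second term of (3), binds the liquid.

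Several questions remain. We have used the BEC condition in the form $\mu=0$. Our bound on the vapor density is not fine enough for a comparison with the ideal critical density $\zeta(3/2)(T/4\pi)^{3/2}$. We have also not proved off-diagonal long-range order in the liquid, since (14) allowed us to avoid controlling its phase. These questions, the critical point at higher temperature, and the extension to trapped gases are left open.

---

[1] S. Koh, *Attractive Boson and the Gas-Liquid Condensation*, arXiv preprint (September 2000); see also arXiv:cond-mat/0305614.

[2] C. N. Yang and T. D. Lee, Phys. Rev. **87**, 404 (1952).

[3] L. W. Bruch, Phys. Rev. B **13**, 2873 (1976).

[4] A. Bulgac, Phys. Rev. Lett. **89**, 050402 (2002); W. Zwerger, arXiv:1906.01273; D. T. Son, M. Stephanov and H.-U. Yee, arXiv:2006.01156.

[5] D. S. Petrov, Phys. Rev. Lett. **115**, 155302 (2015); D. S. Petrov and G. E. Astrakharchik, *ibid.* **117**, 100401 (2016).

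[6] J. L. Lebowitz and O. Penrose, J. Math. Phys. **7**, 98 (1966); E. H. Lieb, *ibid.* **7**, 1016 (1966).

[7] J. V. Pulé and V. A. Zagrebnov, arXiv:math-ph/0603061.

[8] J. L. Lebowitz, A. Mazel and E. Presutti, J. Stat. Phys. **94**, 955 (1999).

[9] F. Baffioni, T. Kuna, I. Merola and E. Presutti, *A liquid vapor phase transition in quantum statistical mechanics*, mp_arc 04-108.

[10] Q. He, I. Jauslin, J. Lebowitz and R. Peled, arXiv:2510.24825; D. Dereudre and C. Renaud-Chan, arXiv:2602.11078.

[11] OpenAI, *A continuum temperature singularity for a radial pair potential* and *A radial continuum phase transition with algebraic decay*, preprints, github.com/openai/math (2026).

[12] T. Kennedy, Commun. Math. Phys. **100**, 447 (1985).

[13] D. Ruelle, *Statistical Mechanics: Rigorous Results* (Benjamin, 1969), proves existence of the limit with Dirichlet boundary conditions. The periodic free energy differs by $O(L^2)$. To see this, apply the cut of Lemma 4(a), with $\varphi=0$, to the translation-invariant Gibbs state along three planes.

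[14] M. Lewin, J. Funct. Anal. **260**, 3535 (2011).

[15] M. Lewin, P. T. Nam, S. Serfaty and J. P. Solovej, Commun. Pure Appl. Math. **68**, 413 (2015); see also R. Seiringer, Commun. Math. Phys. **306**, 565 (2011).

[16] L. Modica and S. Mortola, Boll. Un. Mat. Ital. B **14**, 285 (1977).

[17] S. A. Pirogov and Ya. G. Sinai, Theor. Math. Phys. **25**, 1185 (1975); M. Zahradník, Commun. Math. Phys. **93**, 559 (1984).

[18] E. H. Lieb and M. B. Ruskai, J. Math. Phys. **14**, 1938 (1973).

[19] Á. Timár, Proc. Amer. Math. Soc. **141**, 475 (2013).
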